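# Shock formation for the inviscid primitive equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Collot, Ibrahim and Lin described a stable blow-up of $u_X$ on the symmetry axis of the two-dimensional inviscid primitive equations. The solution itself has so far been constructed up to the blow-up time only in a region that collapses onto the axis. We construct it in a fixed neighbourhood of the axis, under an explicit sign condition and with no smallness assumption. The velocity stays bounded, forms a $C^{1/3}$ cusp, and converges to a Burgers profile times an exponential boundary layer. For an open set of odd periodic data, this shock is the first singularity in the whole channel. We also determine every $C^2$ blow-up of the axis equation, up to an error that tends to zero.

## 1. Introduction

We consider, for $0\le Z\le1$,
$$u_t+uu_X+wu_Z+p_X=0,\quad p_Z=0,\quad u_X+w_Z=0,\quad w|_{Z=0,1}=0. \tag{1.1}$$
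If $u$ is odd in $X$, then $A(t,Z)=-u_X(t,0,Z)$ solves the inviscid Proudman–Johnson equation
$$A_t-A^2+\Big(\int_0^ZA\Big)A_Z+2\int_0^1A^2\,dZ=0,\qquad \int_0^1A\,dZ=0. \tag{1.2}$$
We write $T$ for its blow-up time and $\tau=T-t$.

### Previous results

Analytic data give local solutions of (1.1) [8], and these can break down [2, 11]. A Lagrangian solution formula for (1.2), and blow-up criteria in terms of the maxima of the datum, are known from [4, 9].

The main theorem of Collot, Ibrahim and Lin [5] states that, for data close in $C^2$ to a concentrated exponential,
$$A=\tau^{-1}\big(e^{-Z|\log\tau|}+O(|\log\tau|^{-\delta})\big).$$
It was extended to variable temperature in [7].

The strongest results I know of are those of Collot, Ibrahim and Qian [6]. For an open set of data they prove:

* an expansion of $A$ with remainder $O\big(\tau^{-1}|\log\tau|^{-2}(\log|\log\tau|)^2\big)$;
* the existence of $f_\infty=\lim_{t\to T}\tau^4u_{XXX}(t,0,0)$;
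* the existence of an analytic solution of (1.1) in the shrinking region $|X|<c\tau^{3/2}$.

Both [5] and [6] note that $u$ might become singular off the axis before time $T$. In [6] it is suggested that the sign of $f_\infty$ may be relevant to this question.

### New results

Call a real function $u_0$ *admissible* if it is odd in $X$, has zero mean in $Z$, and is holomorphic near $X=0$ with values in $C^2[0,1]$. Write
$$u_0=-a_0(Z)X+b_0(Z)X^3+O(X^5),\qquad h=\max a_0-a_0,\qquad G(\epsilon)=\int_0^1\frac{dy}{\epsilon+h(y)}.$$
We use the hypothesis

**(H)** $a_0$ attains its maximum only at $Z=0$, and $a_0'(0)<0$.

Up to the reflection $Z\mapsto1-Z$, this covers every $C^2$ datum for which (1.2) blows up, except those with a maximum at both endpoints (see §3). Under (H) the following integrals converge:
$$T=\int_0^\infty G^2\,d\epsilon,\qquad B=4\int_0^\infty G(\epsilon)^3\int_0^1\frac{b_0(0)-b_0(y)}{(\epsilon+h(y))^2}\,dy\,d\epsilon. \tag{1.3}$$

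**Theorem 1 (the shock).** *Let $u_0$ be admissible and satisfy (H). Then (1.2) blows up at the time $T$ in (1.3), and $\tau^4u_{XXX}(t,0,0)\to6B$.*

*(a) Suppose $B>0$. There is $X_0>0$ such that (1.1) has a classical solution with datum $u_0$ for $0\le t\le T$, $|X|\le X_0$, $(t,X)\ne(T,0)$. Let $\Psi(\tau,X)$ be the real root of*
$$X=-\tau\Psi-B\Psi^3,$$
*and set $\Delta=\tau+|X|^{2/3}$ and $L=\log(3+1/\Delta)$. In this whole domain, and for all $Z\in[0,1]$,*
$$\big|u-\Psi e^{-LZ}\big|\le C|\Psi|\frac{\log L}{L},\qquad |u_X|\le\frac C\Delta,\qquad |u_Z|\le CL|\Psi|. \tag{1.4}$$

*(b) Suppose $B<0$. Then the solution continues analytically in $X$ from the axis to points $(t_j,X_j)\to(T,0)$, with $t_j<T$, at which $(T-t_j)|u_X(t_j,X_j,0)|\to\infty$. In particular, the gradient bound in (a) fails.*

In case (a), $u$ is bounded in $C^{1/3}$ up to time $T$. The exponent is optimal, since
$$u(T,X,Z)=-(X/B)^{1/3}\big(|X|^{2Z/3}+o(1)\big)\qquad(X\to0).$$
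Moreover, locally uniformly on $\mathbb R\times[0,\infty)$,
$$\tau^{-1/2}u\big(t,\tau^{3/2}\xi,z/|\log\tau|\big)\longrightarrow\Psi(1,\xi)e^{-z}.$$
The conditions (H) and $B>0$ are open for $(a_0,b_0)\in C^1\times C^1$, by dominated convergence.

**Theorem 2 (the whole channel).** *There is $\delta_0>0$ with the following property. Let $0<\nu_0\le\delta_0$ and*
$$u_0=-\sin X\,\big(e^{-Z/\nu_0}-\nu_0(1-e^{-1/\nu_0})\big)+\tilde u_0.$$
*Assume that $\tilde u_0$ is admissible, $2\pi$-periodic, and holomorphic in $|\operatorname{Im}X|<1$ with values in $C^2[0,1]$, and that $|\tilde u_0|+\nu_0|\partial_Z\tilde u_0|\le\delta_0$ there. Then (H) holds and $B>0$. The solution exists, is periodic, and is classical for all $X\in\mathbb R$ and $0\le t\le T$, except at $t=T$, $X\in2\pi\mathbb Z$. Near the axis it satisfies (1.4).*

**Theorem 3 (all blow-ups on the axis).** *Suppose the solution of (1.2) with datum $a_0\in C^2[0,1]$ blows up at $T<\infty$. Then the set $\mathcal M$ of maximum points of $a_0$ lies in $\{0,1\}$, and $k_i=1/|a_0'(i)|$ is finite for $i\in\mathcal M$. Put $k=\sum_{i\in\mathcal M}k_i$. There is $c_*>0$ such that, with $\nu(t)\to0$ defined by*
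$$\tau=c_*(\nu^{-2}+2\nu^{-1}+2)e^{-1/\nu},$$
*we have, uniformly in $Z$,*
$$A(t,Z)=\frac{1+2\nu+2\nu^2}{\tau}\Big(\sum_{i\in\mathcal M}e^{-k|Z-i|/(k_i\nu)}-\nu\Big)+O(\nu^2). \tag{1.5}$$

The criterion on $\mathcal M$ is known [9]; the new part is (1.5). It removes the closeness assumption of [5, 6] and replaces their unbounded remainders by $O(|\log\tau|^{-2})$.

All stability statements here are within the odd class. We do not treat $B=0$ beyond the shrinking region, and we do not claim that $B<0$ forces an earlier singularity.

### Method and credit

We use the semi-Lagrangian coordinates of Zakharov and Brenier [12, 1], in which the fluid is a family of Burgers flows coupled only through the pressure. The number $B$ turns out to be conserved. We derive this from the transport of the Cauchy transform of the velocity profile, an idea from the theory of the Benney equations (Zakharov, Teshukov; see [12, 3]).

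As in [6], we then estimate all Taylor coefficients on the axis. In our coordinates this gives convergence to an explicit pressureless solution for $|X|\lesssim\tau^{3/2}$. Finally, starting from *each* time close to $T$, we continue the solution up to $T$ on a trapezoid beside the axis, using Nagumo-type norms (see [10]). These trapezoids fill out a fixed neighbourhood.

## 2. Layer coordinates

For $y\in[0,1]$ consider
$$v_t+vv_X=-p_X,\quad H_t+(vH)_X=0,\quad p=-\int_0^1v^2H\,dy,\qquad (v,H)|_{t=0}=(u_0(X,y),1). \tag{2.1}$$
A *layer solution* near a set of real points $(t,X)$ is a solution of these equations that is continuous in $(t,X,y)$, real for real $X$, and holomorphic in $X$ on a complex neighbourhood independent of $y$.

**Lemma 2.1.** *If two layer solutions are defined near $[t',t'']\times\{X\}$ and agree near $X$ at time $t'$, they agree near the whole segment.*

*Proof.* Work on a disc of radius $R$ about $X$. The difference satisfies $f_t=\partial_X(Mf)$, where $M(t,X)$ is a bounded operator on $C[0,1]^2$. Applying Cauchy's estimate $j$ times gives
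$$|f(t)|\le C\,\frac{(Cj(t-t')/R)^j}{j!}$$
on the disc of radius $R/2$. So $f=0$ there for a short time, and hence on the full disc. Repeat the argument. ∎

Let a solution of (2.1) be given on a relatively open set $\mathcal R\subset[0,T]\times\mathbb R$. Call $\mathcal R$ *good* if, from each of its points, the segment $X=\text{const}$ and all backward characteristics $\dot X=v(t,X,y)$ stay in $\mathcal R$ down to $t=0$.

**Lemma 2.2.** *On a good set, the formulas*
$$\gamma=\int_0^yH\,dy',\qquad u(t,X,\gamma)=v,\qquad w(t,X,\gamma)=\gamma_t+v\gamma_X$$
*define a classical solution of (1.1). If $x$ is the initial point of the characteristic through $(t,X,y)$, then*
$$u_Z(t,X,\gamma)=\partial_Zu_0(x,y). \tag{2.2}$$

*Proof.* The functions $M_0=\int H\,dy-1$ and $M_1=\int vH\,dy$ vanish initially and satisfy $\partial_tM_0=-\partial_XM_1$ and $\partial_tM_1=-p_XM_0$. By the argument of Lemma 2.1 they vanish identically.

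The characteristics solve $\ddot\chi=-p_X(t,\chi)$ with $\chi(0)=x$ and $\dot\chi(0)=u_0(x,y)$. Along them $v=\dot\chi$ and $1/H=\chi_x=\exp\int v_X\,dt>0$. By the implicit function theorem, $v$ and $H$ are as regular in $y$ as $u_0$. Thus $y\mapsto\gamma$ is a diffeomorphism of $[0,1]$.

The chain rule gives $u_t+uu_X+wu_Z=v_t+vv_X$ and $H(u_X+w_Z)=H_t+(vH)_X$. Also $w=0$ at $y=0,1$. Finally, $u_Z=v_y/H=\chi_x\dot\chi_y-\dot\chi_x\chi_y$ is a constant Wronskian, which gives (2.2). ∎

If $u_0$ is analytic in $(X,Z)$, so is $u$. In any other odd analytic solution, the material lines issuing from $Z=y$ are graphs near the axis, so they define a layer solution there. By Lemma 2.1 and the identity theorem, our solution therefore agrees with the usual analytic solution as long as the latter exists.

## 3. The axis

Write
$$v=-aX+bX^3+\cdots,\qquad H=J\rho,\qquad \rho=1+rX^2+\cdots,\qquad d\mu_t=J\,dy,$$
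where $a,b,r,J$ depend on $(t,y)$. At lowest order, (2.1) reads
$$a_t=a^2-P_1,\qquad J_t=aJ,\qquad P_1=2\int a^2d\mu_t. \tag{3.1}$$
This ODE in $C[0,1]^2$ is the Lagrangian form of (1.2), with $A(t,\int_0^yJ)=a(t,y)$.

Its solution is explicit [4, 9]. Define $\epsilon(t)$ by $t=\int_\epsilon^\infty G^2$ and write $G=G(\epsilon(t))$. Then
$$\varphi=\frac{\epsilon}{\epsilon+h},\qquad J=\frac{\varphi}{\epsilon G},\qquad n=\int\varphi\,d\mu_t=-\frac{\epsilon G'}{G},\qquad a=\frac{\varphi-n}{\epsilon G^2}. \tag{3.2}$$

To check this, note that $\dot\epsilon=-G^{-2}$, so $a=J_t/J$. As functions of $t$, $G$ and $\epsilon G$ have constant Wronskian. Since $1/J=\epsilon G+hG$, the quantity $J(1/J)_{tt}=a^2-a_t$ is independent of $y$. Differentiating $\int J\,dy=1$ twice identifies it with $P_1$. Finally, $(a,J)\to(a_0,1)$ as $\epsilon\to\infty$.

### Proof of Theorem 3

If $a_0'$ vanishes at a maximum point, then $G\ge c\epsilon^{-1/2}$ for small $\epsilon$, and (3.2) is global in time. So $\mathcal M\subset\{0,1\}$, with nonzero slopes.

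Suppose $0\in\mathcal M$. On $[0,\frac12]$ we have $h\asymp y$ and $|1-k_0h'|\le Ch$. Hence, for $y\le\frac12$,
$$\int_0^y\frac{dy'}{\epsilon+h}=-k_0\log\varphi+O(y),\qquad \int_0^{1/2}\frac{dy}{(\epsilon+h)^2}=\frac{k_0}{\epsilon}+O(|\log\epsilon|). \tag{3.3}$$
The symmetric statements hold if $1\in\mathcal M$. On a half-interval containing no maximum, $h\ge c$.

Thus $-G'=k/\epsilon+O(|\log\epsilon|)$. Integrating, there is $c_0>0$ such that, with $\Lambda=\log(c_0/\epsilon)$,
$$G=k\Lambda(1+O(\epsilon)),\qquad n=\Lambda^{-1}+O(\epsilon).$$
So $\max a\to\infty$ as $\epsilon\to0$, the blow-up time is $\int_0^\infty G^2$, and
$$\tau=\int_0^\epsilon G^2=k^2\epsilon(\Lambda^2+2\Lambda+2)(1+O(\epsilon)).$$
With $c_*=k^2c_0$ this gives
$$\frac1\nu=\Lambda+O(\epsilon),\qquad \frac1{\epsilon G^2}=\frac{1+2\nu+2\nu^2}{\tau}(1+O(\epsilon)).$$

Let $Z=\int_0^yJ$. If $0\in\mathcal M$, then (3.3) gives $e^{-GZ/k_0}=\varphi(1+O(y))=\varphi+O(\epsilon)$ for $y\le\frac12$. By monotonicity this exponential is $O(\epsilon)$ for $y\ge\frac12$. The other endpoint is symmetric. Replacing $G$ by $k/\nu$ changes each exponential by $O(\epsilon)$, so
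$$\varphi=\sum_{i\in\mathcal M}e^{-k|Z-i|/(k_i\nu)}+O(\epsilon). \tag{3.4}$$
Insert this in (3.2) and use $\epsilon/\tau=O(\nu^2)$. ∎

### Quantitative bounds

From now on (H) holds. Choose $N\ge2$ and $0<\sigma\le N$ such that $u_0$ is holomorphic and bounded by $N$ for $|X|\le1/N$, and
$$\min(y/\sigma,1/N)\le h(y)\le N,\qquad |b_0(0)-b_0(y)|\le Nh(y). \tag{3.5}$$
If $B>0$, we also require $B\ge1/N$. Then
$$\frac1{\epsilon+N}\le G\le N\log\Big(1+\frac1{N\epsilon}\Big),\qquad T+|B|\le C(N),\qquad |a|\le N\Big(1+\frac N\epsilon\Big).$$

Set
$$m=a(t,0)>0,\quad \alpha=\frac am,\quad s=\log J(t,0)=-\log(\epsilon G),\quad \kappa=2\int\alpha^2d\mu_t,\quad \omega=\frac{\sigma+N^2\epsilon}{G}.$$
By (3.1),
$$ds=m\,dt,\qquad m_s=(1-\kappa)m,\qquad \alpha_s=(\alpha-1)(\alpha+\kappa). \tag{3.6}$$
The function $\omega$ decreases to $0$ as $t\to T$. It will measure the strength of the pressure.

Let $l(\lambda)=\log(1+1/\lambda)$. Note that $l\ge1/(1+\lambda)$ and $l\in L^2\cap L^4(0,\infty)$.

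**Lemma 3.1.** *Suppose $\omega\le\frac12$, and let $g(\lambda)=\int(\lambda+1-\alpha)^{-1}d\mu_t$ for $\lambda>0$. Then $|\alpha|\le1$ and, with an absolute constant $C$,*
$$n+\sup|\alpha-\varphi|+\int|\alpha|\,d\mu_t+\kappa+|m\tau-1|\le C\omega,$$
$$\int\frac{|\alpha|\,d\mu_t}{\lambda+1-\alpha}+\Big|g(\lambda)-\frac1{1+\lambda}\Big|\le C\omega\, l(\lambda).$$

*Proof.* For decreasing $F\ge0$, (3.5) gives $\int_0^1F(h)\,dy\le F(1/N)+\sigma\int_0^\infty F$. Therefore
$$n=\frac1G\int\frac{\epsilon\,dy}{(\epsilon+h)^2}\le\omega,\qquad \int\frac{\varphi\,d\mu_t}{\lambda+1-\varphi}=\frac1G\int\frac{\epsilon\,dy}{(\lambda\epsilon+(1+\lambda)h)(\epsilon+h)}\le\omega\,l(\lambda).$$
Since $\alpha=(\varphi-n)/(1-n)$, we have $\varphi-2\omega\le\alpha\le\varphi$. Now use the identity
$$\frac1{\lambda+1-x}=\frac1{1+\lambda}\Big(1+\frac{x}{\lambda+1-x}\Big),$$
first with $x=\varphi$ and then with $x=\alpha$. This gives every claim except the one on $m\tau$. For that, the formula for $T$ applied to the datum $A(t,\cdot)$ gives $m\tau=\int_0^\infty g^2d\lambda=1+O(\omega)$. ∎

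Let $\omega_0$ be a small absolute constant, fixed in §§4–5. Choose $t_0$ with $\omega(t_0)\le\omega_0$ and $\epsilon_0:=\epsilon(t_0)\le1$, and put $s_0=s(t_0)$. Constants $C_*$ depend only on $N$ and $\epsilon_0$. By the bounds above, $t_0$, $s_0$, $m(t_0)^{\pm1}$ and $J(t_0,\cdot)^{\pm1}$ are at most $C_*$.

## 4. The cubic coefficient

For $F=\sum F_j(y)\xi^j$ define
$$\|F\|_0=\sum_j\sup_y|F_j|,\qquad \|F\|_1=\|F_\xi\|_0.$$
The first is an algebra norm, and $\|F\tilde F\|_1\le\|F\|_1\|\tilde F\|_0+\|F\|_0\|\tilde F\|_1$. Derivatives of norms are upper Dini derivatives.

The Taylor coefficients of an odd $v$ and an even $\rho$ solve a triangular system. For $j\ge1$, the coefficient of $X^{2j+1}$ in $v$ and that of $X^{2j}$ in $\rho$ solve a linear ODE in $C[0,1]^2$, forced by lower coefficients. So all coefficients exist on $[0,T)$.

The norm estimates below are applied first to the series truncated at degree $2j+1$. They are uniform in $j$, and so prove convergence.

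**Lemma 4.1.** *For $t'<T$ there are $R_0>0$ and $K>1+\sup_{t\le t'}|a|$, depending only on $N$ and $\epsilon(t')$, such that (2.1) has a layer solution for $t\le t'$, $|X|<R(t):=R_0e^{-Kt}$. Writing $X=R\xi$, $v=R(-a\xi+V)$ and $\rho=1+S$, we have $\|V\|_0+\|S\|_0\le1$.*

*Proof.* The equations are
$$V_t+K(\xi V_\xi-V)=\partial_\xi\Big[a\xi V-\tfrac12V^2+\int\big((V-a\xi)^2(1+S)-a^2\xi^2\big)d\mu_t\Big],$$
$$S_t+K\xi S_\xi=a\xi S_\xi-\partial_\xi[V(1+S)].$$
Here $V=O(\xi^3)$ and $S=O(\xi^2)$. Let $Y_i=\|V\|_i+\|S\|_i$. While $Y_0\le1$,
$$\dot Y_0\le\big(-\tfrac23K+C(1+\sup|a|)^2\big)Y_1.$$
Take $K$ large, and take $R_0$ so small that $Y_0(0)\le\frac12$. ∎

Write $-p_X=P_1X+P_3X^3+\cdots$. Put $b^*=b(t,0)$, and $D=(b^*-b)/(m-a)$ for $y>0$. From (2.1),
$$b_t=4ab+P_3,\quad r_t=2ar-3b,\quad D_t=4b^*+(3a-m)D,\quad P_3=4\int(a^2r-2ab)\,d\mu_t. \tag{4.1}$$
By (3.5), $D$ is bounded on compact subintervals of $[0,T)$.

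**Lemma 4.2 (conservation law).** *For every $t<T$,*
$$B=4\int_m^\infty\Big(\int\frac{d\mu_t}{\zeta-a}\Big)^3\int\Big[\frac{b^*-b}{(\zeta-a)^2}+\frac r{\zeta-a}\Big]d\mu_t\,d\zeta. \tag{4.2}$$

*Proof.* For $c$ outside the range of $v(t,X,\cdot)$, let $\Gamma=\int H(v-c)^{-1}dy$. By (2.1) and the first step in the proof of Lemma 2.2,
$$\Gamma_t+c\Gamma_X-p_X\Gamma_c=-\partial_X\int H\,dy=0.$$
For $c=-\zeta X$ with $\zeta>m$, expand $\Gamma=X^{-1}F+X\tilde F+O(X^3)$, where
$$F=\int\frac{d\mu_t}{\zeta-a},\qquad \tilde F=\int\Big[\frac r{\zeta-a}-\frac b{(\zeta-a)^2}\Big]d\mu_t.$$
Let $\mathcal L=\partial_t+(\zeta^2-P_1)\partial_\zeta$. Comparing powers of $X$, and differentiating the first identity in $\zeta$, gives
$$\mathcal LF=-\zeta F,\qquad \mathcal L\tilde F=\zeta\tilde F+P_3F_\zeta,\qquad \mathcal LF_\zeta=-3\zeta F_\zeta-F.$$

The integrand in (4.2) is $I=F^3(\tilde F-b^*F_\zeta)$. Since $\dot b^*=4mb^*+P_3$,
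$$\mathcal LI+2\zeta I=b^*\partial_\zeta\big[(\zeta-m)F^4\big].$$
In the variable $\lambda=\zeta-m$, using $\dot m=m^2-P_1$, this becomes
$$\partial_tI+\partial_\lambda\big[(2m\lambda+\lambda^2)I-b^*\lambda F^4\big]=0.$$

On compact time intervals, $D,r,J$ are bounded and $m-a\ge cy$. Hence $|I|\lesssim F^4\lesssim l(\lambda)^4$, and the flux vanishes at $\lambda=0$ and at $\lambda=\infty$. So $\int I\,d\lambda$ is constant. At $t=0$, (4.2) is the definition (1.3). ∎

Define
$$\beta=\frac{b^*}{m^4},\quad \tilde D=\frac D{m^3}-\beta(1+\alpha+\alpha^2+\alpha^3),\quad \tilde r=\frac r{m^3}+3\beta\alpha^3,\quad q=\sup|\tilde D|+\tfrac1{12}\sup|\tilde r|.$$
Then $b/m^4=\beta\alpha^4-(1-\alpha)\tilde D$. Also $q(s_0)\le C_*$, by Lemma 4.1 and (4.1).

**Lemma 4.3.** *If $\omega_0$ is small enough, then for $s\ge s_0$, with an absolute constant $C$,*
$$q_s\le-\tfrac14q+C\omega|B|,\qquad \sup_y|b/m^4-B\alpha^4|\le C(q+\omega|B|).$$

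*Proof.* By (3.6), (4.1) and Lemma 3.1, the following hold up to errors $O(\omega(|\beta|+q))$:
$$\beta_s=0,\qquad \tilde D_s=-(4-3\alpha)\tilde D,\qquad \tilde r_s=-(3-2\alpha)\tilde r+3(1-\alpha)\tilde D.$$
Since $|\alpha|\le1$, we get
$$q_s\le-\tfrac12q+C\omega(|\beta|+q). \tag{4.3}$$

Substituting $\zeta=m(1+\lambda)$ in (4.2) gives
$$B=4\int_0^\infty g^3\int\Big[\frac{\beta(1-\alpha^4)+(1-\alpha)\tilde D}{(\lambda+1-\alpha)^2}+\frac{\tilde r-3\beta\alpha^3}{\lambda+1-\alpha}\Big]d\mu_t\,d\lambda.$$
Considering $|\alpha|\le\frac12$ and $|\alpha|\ge\frac12$ separately shows that
$$\Big|\frac{1-\alpha^4}{(\lambda+1-\alpha)^2}-\frac1{(1+\lambda)^2}\Big|\le\frac{C|\alpha|}{\lambda+1-\alpha}.$$
By Lemma 3.1, the inner integral is therefore $\beta(1+\lambda)^{-2}+O((\omega|\beta|+q)l(\lambda))$. As $4\int_0^\infty(1+\lambda)^{-5}d\lambda=1$, we obtain $B=\beta+O(\omega|\beta|+q)$.

For small $\omega_0$ this gives $|\beta-B|\le C(q+\omega|B|)$. Together with (4.3), both claims follow. ∎

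In particular $\beta\to B$. Since $m\tau\to1$, this proves $\tau^4u_{XXX}(t,0,0)=6\tau^4b^*\to6B$.

## 5. The inner region

For small $\eta>0$ and $t\ge t_0$, put
$$\ell=\eta m^{-3/2},\qquad X=\ell\xi,\qquad v=m\ell\,U(s,\xi,y),\qquad \bar B=\eta^2B.$$
Then (2.1) becomes
$$\begin{aligned}&U_s+(1-\kappa)\big(\tfrac32\xi U_\xi-\tfrac12U\big)+UU_\xi=\partial_\xi\int U^2\rho\,d\mu_t,\\ &\rho_s+\tfrac32(1-\kappa)\xi\rho_\xi+(U\rho)_\xi+\alpha\rho=0.\end{aligned} \tag{5.1}$$

We compare with the family $(\bar v,\bar\rho)(\theta,\xi;\alpha)$ defined by
$$\alpha\xi+(1-\alpha\theta)\bar v+\bar B\alpha\bar v^3=0,\qquad \bar\rho=\frac1{1-\alpha\theta+3\bar B\alpha\bar v^2}. \tag{5.2}$$
On any branch of simple roots, implicit differentiation gives
$$\bar v_\xi=-\alpha\bar\rho,\qquad \bar v_\theta=\alpha\bar\rho\bar v,\qquad \alpha\bar v_\alpha=\bar\rho\bar v. \tag{5.3}$$
Consequently the family solves the pressureless system
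$$\bar v_\theta+\bar v\bar v_\xi=0,\qquad \bar\rho_\theta+(\bar v\bar\rho)_\xi=0. \tag{5.4}$$

Let $(\bar U,\bar\Sigma)$ be its value at $\theta=0$, on the branch
$$\bar U=-\alpha\xi\,\psi(\bar B\alpha^3\xi^2),\qquad \psi(z)+z\psi(z)^3=1,\qquad\psi(0)=1.$$
Put $\bar V=\bar U+\alpha\xi=\bar B\alpha^4\xi^3+\cdots$. For small $|\bar B|$ and $|\alpha|\le1$,
$$\|\bar V\|_1+\|\bar\Sigma-1\|_1\le C|\bar B|,\qquad \|\bar U/\alpha\|_1+\|\bar U_\alpha\|_0+\|\bar\Sigma_\alpha\|_0\le C. \tag{5.5}$$

**Proposition 5.1.** *If $\omega_0$ is small enough, there is $\eta_0=\eta_0(N,\epsilon_0)>0$ with the following property. For $\eta\le\eta_0$ and $s\ge s_0$, the solution is holomorphic in $|\xi|<1$. It satisfies $|U+\alpha\xi|\le|\xi|^3/10$ there, and*
$$|U-\bar U|+|\rho-\bar\Sigma|\le C_*\mathcal E(s),\qquad \mathcal E(s):=e^{-(s-s_0)/20}+\int_{s_0}^se^{-(s-s')/20}\omega(s')\,ds'.$$
*Here $\bar U$ and $\bar\Sigma$ are evaluated at $\alpha=\alpha(s,y)$.*

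*Proof.* The formula for $\bar U$ and (5.3) give
$$\alpha\bar U_\alpha=\tfrac32\xi\bar U_\xi-\tfrac12\bar U,\qquad \alpha^2\bar U_\alpha+\bar U\bar U_\xi=0,$$
$$\alpha\bar\Sigma_\alpha=\tfrac32\xi\bar\Sigma_\xi,\qquad \alpha^2\bar\Sigma_\alpha+(\bar U\bar\Sigma)_\xi+\alpha\bar\Sigma=0.$$
By (3.6) and (5.1), the differences $W=U-\bar U=O(\xi^3)$ and $S=\rho-\bar\Sigma=O(\xi^2)$ therefore solve
$$\begin{aligned}W_s+(1-\kappa)\big(\tfrac32\xi W_\xi-\tfrac12W\big)-\alpha(\xi W)_\xi&=\partial_\xi\Big[\int U^2\rho\,d\mu_t-\bar VW-\tfrac12W^2\Big]+\kappa\bar U_\alpha,\\ S_s+\big(\tfrac32(1-\kappa)-\alpha\big)\xi S_\xi&=-\partial_\xi\big[\bar VS+W\bar\Sigma+WS\big]+\kappa\bar\Sigma_\alpha.\end{aligned} \tag{5.6}$$

*Damping.* Take $\omega_0$ so small that $\kappa\le1/45$. For $j\ge5$, the coefficient $W_j$ is damped at the rate
$$(1-\kappa)\frac{3j-1}2-\alpha(j+1)\ge\frac j6.$$
The coefficient $S_j$ is damped at a rate at least $j/3$. The remaining coefficient is controlled by Lemma 4.3:
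$$w_3:=\sup_y|W_3|\le C\eta^2(q+\omega|B|)\le C_*\eta^2.$$

*Right-hand sides.* Put
$$Y_i=\|W-W_3\xi^3\|_i+\tfrac1{20}\|S\|_i,\qquad \Pi=(|\bar B|+\omega+Y_0+w_3)(Y_1+w_3),$$
and suppose $Y_0+w_3\le1$. In
$$U^2\rho=\bar U^2\bar\Sigma+\bar U^2S+2\bar UW\rho+W^2\rho,$$
each of the first three terms has a factor $\alpha$. By Lemma 3.1, $\|\int\alpha F\,d\mu_t\|_1\le C\omega\|F\|_1$. Using (5.5), the right-hand sides of (5.6) have $\|\cdot\|_0$ norms at most $C(\omega+\Pi)$ and $\|W\|_1+C(\omega+\Pi)$, respectively. Hence
$$\partial_sY_0\le-\tfrac1{10}Y_1+C\Pi+C(\omega+w_3),$$
with $C$ absolute.

*Closing the estimate.* Since $Y_0\le Y_1$, there is a small absolute $c_1>0$ such that
$$\partial_sY_0\le-\tfrac1{20}Y_0+C(\omega+w_3) \tag{5.7}$$
as long as $|\bar B|,\omega,Y_0,w_3\le c_1$. By Lemma 4.1, $Y_0(s_0)\le C_*\eta^2$ once $\ell(t_0)\le R(t_0)$.

Choose $\omega_0$, and then $\eta_0$, so small that $|\bar B|$, $Y_0(s_0)$ and $20C(\omega+w_3)$ are at most $c_1/2$. Then $Y_0\le c_1/2$ for all $s\ge s_0$. This proves convergence of the series and, as $c_1$ is small, the bound on $U+\alpha\xi$. Integrating (5.7) and the inequality for $q$ gives $Y_0+w_3\le C_*\mathcal E$. ∎

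Since $\omega$ is decreasing, we also have $\omega\le\mathcal E$.

Extend $\ell$ by $\ell(t)=\ell(t_0)e^{K(t_0-t)}\le R(t)$ for $t\le t_0$. Then $\ell$ decreases strictly to $0$. Let
$$\mathcal I=\{0\le t<T,\ |X|<\ell(t)\}.$$
Along a real characteristic in $\mathcal I$ with $X\neq0$ and $t\ge t_0$,
$$\frac{d}{ds}\log|\xi|=\tfrac32(1-\kappa)+\frac U\xi\ge\frac13,\qquad \Big|\frac d{ds}\log|XJ|\Big|=\Big|\frac U\xi+\alpha\Big|\le\xi^2.$$
For $t\le t_0$ we have $|v|<K|X|$. Thus $\mathcal I$ is good. Moreover $\int\xi^2ds\le C$ and $J\le e^s$, so the initial point $x$ of the characteristic through $(t,X)\in\mathcal I$ satisfies
$$|x|\le C_*e^{s(t)}|X|. \tag{5.8}$$

## 6. Continuation on a trapezoid

For a probability measure $\mu$ on $[0,1]$, consider
$$\tilde v_\theta+\tilde v\tilde v_\xi=\partial_\xi\int\tilde v^2\tilde\rho\,d\mu,\qquad \tilde\rho_\theta+(\tilde v\tilde\rho)_\xi=0. \tag{6.1}$$
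Let $\xi_-<\xi_+$ be affine functions on $[0,\Theta]$, and let
$$Q=\{0\le\theta\le\Theta,\ \xi_-(\theta)<\xi<\xi_+(\theta)\}.$$
Let $(\bar v,\bar\rho)(\theta,\xi;\alpha)$ be any solution of (5.4) that is real-analytic near $\overline Q\times[0,1]$. Assume that $\bar v=0$ for $\alpha=0$, and that for all $\alpha\in[0,1]$
$$\bar v<\xi_-'\ \text{ on the left side},\qquad \bar v>\xi_+'\ \text{ on the right side}. \tag{6.2}$$
In particular, the time slices of $Q$ shrink. Fix a complex neighbourhood $\mathcal O$ of the closed base on which $(\bar v,\bar\rho)|_{\theta=0}$ is holomorphic.

**Lemma 6.1.** *There are $C,\delta_*>0$ and a relatively open set $\Omega\subset[0,\Theta]\times\mathbb C$ containing $Q$ with the following property. Let $\mu$ be any probability measure and $\alpha:[0,1]\to[0,1]$ any continuous function, and evaluate $\bar v,\bar\rho$ at $\alpha(y)$. Suppose the data for (6.1) are continuous, holomorphic in $\mathcal O$, real for real $\xi$, and satisfy*
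$$\delta:=\int\alpha\,d\mu+\sup_{\mathcal O\times[0,1]}\big(|\tilde v-\bar v|+|\tilde\rho-\bar\rho|\big)\big|_{\theta=0}\le\delta_*.$$
*Then (6.1) has a solution on $\Omega$, continuous and holomorphic in $\xi$, with*
$$|\tilde v-\bar v|+|\tilde\rho-\bar\rho|\le C\delta.$$
*It is real on $Q$, and its real backward characteristics stay in $Q$ down to $\theta=0$.*

*Proof.* **The domain.** Choose $K$ with $|\operatorname{Im}\bar v|\le(K-1)|\operatorname{Im}\xi|$ near $\overline Q$. For small $\iota>0$ put
$$d=\min\big\{\operatorname{Re}\xi-\xi_-(\theta),\ \xi_+(\theta)-\operatorname{Re}\xi,\ \iota e^{-K\theta}-|\operatorname{Im}\xi|\big\},\qquad \Omega=\{d>0\}.$$
We take $\iota$ so small that $\bar v,\bar\rho$ are holomorphic near $\overline\Omega$ and the base of $\Omega$ is relatively compact in $\mathcal O$.

Along a complex characteristic $\dot\xi=\bar v$ in $\Omega$, the third entry decreases at a rate at least $\iota e^{-K\Theta}$. If one of the first two entries is the minimum, the point lies within $2\iota$ of the corresponding side. By (6.2), that entry then also decreases at a definite rate, provided $\iota$ is small. So backward characteristics stay in $\Omega$, and along them
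$$d(\theta')\ge d(\theta)+c(\theta-\theta')\qquad(\theta'\le\theta), \tag{6.3}$$
with $c>0$ independent of $\alpha$.

**The linear estimate.** Let $\mathcal X$ be the Banach algebra of continuous functions on $\Omega\times[0,1]$, holomorphic in $\xi$, with finite norm
$$\|F\|=\sup|F|+\sup d^{1/2}|F_\xi|.$$
As $d$ is $1$-Lipschitz in $\xi$, Cauchy's estimate gives $|F_{\xi\xi}|\le Cd^{-3/2}\|F\|$.

Let $f=\mathcal TF$ solve $f_\theta+(\bar vf)_\xi=F_\xi$ with zero data. Along characteristics,
$$\frac{df}{d\theta}+\bar v_\xi f=F_\xi,\qquad \frac{df_\xi}{d\theta}+2\bar v_\xi f_\xi=F_{\xi\xi}-\bar v_{\xi\xi}f.$$
We have $\int_0^\Theta(d+c\theta)^{-1/2}d\theta\le C$ and $\int_0^\Theta(d+c\theta)^{-3/2}d\theta\le Cd^{-1/2}$. By (6.3), $\mathcal T$ is therefore bounded on $\mathcal X$.

**The fixed point.** The equations for $W=\tilde v-\bar v$ and $S=\tilde\rho-\bar\rho$ are
$$W=W^0+\mathcal T\Big[-\tfrac12W^2+\int(\bar v+W)^2(\bar\rho+S)\,d\mu\Big],\qquad S=S^0-\mathcal T[W\bar\rho+WS].$$
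Here $W^0,S^0$ solve $f_\theta+(\bar vf)_\xi=0$ with the given data, so they have norm $O(\delta)$.

The function $\bar v$ is $\alpha$ times an analytic function, and $\|\int\alpha F\,d\mu\|\le\delta\|F\|$. So both right-hand sides are $O(\delta)$ at $W=S=0$. On a ball of radius $R\le1$, the first has Lipschitz constant $C(\delta+R)$. The second has Lipschitz constant $CR$ in $S$ and a fixed constant $C_1$ in $W$.

In the norm $\|W\|+\|S\|/(4C_1)$, the map is thus a contraction of a ball of radius $C'\delta$ when $\delta_*$ is small. The iteration preserves reality. Finally, for small $\delta_*$ the strict inequalities (6.2) hold for $\tilde v$ near the sides, which gives the last claim. ∎

## 7. Proof of Theorem 1

Fix $t_1\in[t_0,T)$, and use the subscript $1$ for values at $t_1$. Set
$$\theta=m_1(t-t_1),\qquad X=\ell_1\xi,\qquad v=m_1\ell_1\tilde v,\qquad H=J(t_1,y)\tilde\rho,\qquad \mu=\mu_{t_1}. \tag{7.1}$$
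This turns (2.1) into (6.1), with data $(U,\rho)(s_1)$.

We apply Lemma 6.1 with the family (5.2), the unit disc as $\mathcal O$, and $\varphi(t_1,y)\in(0,1]$ as the parameter function. By Lemma 3.1 and Proposition 5.1,
$$\delta\le C_*\mathcal E(s_1),\qquad |m_1\tau_1-1|\le C\mathcal E(s_1). \tag{7.2}$$
For a fixed datum, §3 gives $\omega\asymp\nu\asymp1/s$ as $t\to T$. Hence $\mathcal E=O(\nu)\to0$.

### Existence when $B>0$

Choose $\eta\le\eta_0$ so that $\bar B=\eta_0^2/N$. Then $\bar B$ depends only on $N$ and $\epsilon_0$, and $\eta\ge1/C_*$. Put
$$\xi_*=\frac{\bar B}{64},\qquad \Theta=1+4\xi_*,\qquad \xi_-=\frac{\xi_*(1+\theta)}4,\qquad \xi_+=\frac{1-\theta}2+8\xi_*-2\xi_*\theta.$$
Then $\xi_-\le\frac34\xi_*$ and $2\xi_*\le\xi_+<1$ on $[0,\Theta]$.

For $\xi>0$ and $0<\alpha\le1$, the cubic (5.2) has a unique negative root. It is simple, and it continues analytically to $\bar v=0$ at $\alpha=0$. By (5.3), $|\bar v|$ increases with $\xi$ and with $\alpha$. It equals $\frac12$ when $\alpha=1$ and $\xi=\frac{1-\theta}2+8\xi_*$. So $-\frac12\le\bar v\le0$ on $\overline Q$, and (6.2) holds.

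By (7.2), there is $\mathcal E_*=\mathcal E_*(N,\epsilon_0)>0$ such that $\mathcal E(s_1)\le\mathcal E_*$ implies $\delta\le\delta_*$ and $m_1\tau_1<\Theta$. Choose $t_2\ge t_0$ so that $\mathcal E\le\mathcal E_*$ from $t_2$ on. For every $t_1\ge t_2$ we obtain a layer solution on a trapezoid $Q(t_1)$, whose base lies in $\mathcal I$ and whose top lies beyond time $T$.

These solutions agree on overlaps. Each agrees with the inner solution, by Lemma 2.1. Now let $(t,X)\in Q(t_1)\cap Q(t_1')$ with $t_1<t_1'$. Then $(t_1',X)\in\mathcal I$, so the two solutions agree near $X$ at time $t_1'$, and Lemma 2.1 applies again.

The union of $\mathcal I$, the trapezoids and their mirror images, restricted to $t\le T$, is good. Put
$$X_0=\xi_*\ell(t_2). \tag{7.3}$$
Every $X\in(0,X_0]$ equals $\xi_*\ell(t_X)$ for a unique $t_X\ge t_2$. The point $(t,X)$ lies in $\mathcal I$ for $t\le t_X$, and in $Q(t_X)$ for $t_X\le t\le T$. Lemma 2.2 now gives the required solution.

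### The estimates (1.4)

Constants may now depend on $u_0$. By symmetry and continuity we may assume $X>0$. Use (7.1) with $t_1=\min(t,t_X)$. Then either $\theta=0$ and $0<\xi\le\xi_*$, or $\xi=\xi_*$ and $0\le\theta\le\Theta$.

If $t_1$ stays away from $T$, then $(t,X)$ stays away from $(T,0)$. There (1.4) reduces to $|u|+|u_Z|\le CX$ and $|u_X|\le C$. These follow from compactness, oddness, (2.2) and (5.8).

So let $t_1$ be close to $T$, and write $\nu=\nu(t_1)$. In both cases above, $\Delta\asymp\tau_1\asymp1/m_1$. By §3,
$$\frac1\nu=L+O(\log L),\qquad e^{s_1}\asymp\frac{m_1}\nu.$$
Also $|\Psi|\asymp X/\Delta\asymp m_1X$.

Label the layers by $z=\mu([0,y])$, so that $d\mu=dz$. By (3.4), $\varphi(t_1,y)=\hat\alpha+O(\nu)$, where $\hat\alpha=e^{-z/\nu}$. Proposition 5.1 or Lemma 6.1, together with Cauchy's estimate, gives
$$\tilde v=\bar v+O(\nu\xi),\qquad |\tilde\rho-\bar\rho|+|\tilde v_\xi-\bar v_\xi|+|\tilde\rho_\xi-\bar\rho_\xi|\le C\nu, \tag{7.4}$$
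with $\bar v,\bar\rho$ evaluated at $(\theta,\xi;\hat\alpha)$. By compactness, $\bar\rho\asymp1$.

*The profile.* The last identity in (5.3) says that $\bar\rho=-\nu\,\partial_z\log|\bar v|$. The height of the layer $z$ is therefore
$$Z=\int_0^z\tilde\rho\,dz'=(1+O(\nu))\,\nu\log\frac{\bar v(\theta,\xi;1)}{\bar v(\theta,\xi;\hat\alpha)}.$$
Since $e^{-(1+O(\nu))x}=e^{-x}+O(\nu)$ uniformly for $x\ge0$, this and (7.4) give
$$\tilde v=\bar v(\theta,\xi;1)\big(e^{-Z/\nu}+O(\nu)\big).$$

By scaling, $\Psi(\tau,X)=m_1\ell_1\bar v(1-m_1\tau,\xi;1)$. By (7.2), $1-m_1\tau=\theta+O(\nu)$, and $\partial_\theta\log|\bar v|$ is bounded by (5.3). Hence
$$u=\Psi(\tau,X)\big(e^{-Z/\nu}+O(\nu)\big).$$
Replacing $1/\nu$ by $L$ changes the exponential by $O(\log L/L)$. This is the first estimate.

*The vertical derivative.* The backward characteristic from $(t,X)$ reaches time $t_1$ at a point $X_1$ with $|X_1|<\ell_1$ and $|X_1|\le CX$. By (2.2), (5.8) and $|\partial_Zu_0(x,y)|\le C|x|$,
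$$|u_Z|\le Ce^{s_1}X\le C\frac{m_1X}\nu\le CL|\Psi|.$$

*The horizontal derivative.* Since $\bar\rho\equiv1$ for $\alpha=0$, (7.4) gives $|\tilde\rho_\xi|\le C(\hat\alpha+\nu)$. Integrating in $z$ yields $|\gamma_X|\le C\nu/\ell_1$. Also $|v_X|\le Cm_1$. Therefore
$$|u_X|=|v_X-u_Z\gamma_X|\le Cm_1\le C/\Delta.$$
This proves (a).

### The case $B<0$

Let $\theta_*=1-\frac34|\bar B|$ and $0<\Theta<\theta_*$. For small $\iota'>0$ take
$$\xi_\pm=\pm\Big(\frac{1-\theta}2-\frac{|\bar B|}8-\iota'\theta\Big).$$
For $\theta\le\Theta$ and $0<\alpha\le1$, the map $x\mapsto(1/\alpha-\theta)x-|\bar B|x^3$ has positive derivative on $[-\frac12,\frac12]$, and its range contains $[\xi_-,\xi_+]$. So (5.2) has an analytic branch with $|\bar v|\le\frac12$ on $\overline Q\times[0,1]$, and (6.2) holds.

Lemma 6.1 thus applies for $t_1$ close to $T$. On the bottom layer we have $\varphi=1$ and $u=v$. Hence, at each fixed $(\theta,\xi)\in Q$,
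$$\tau|u_X(t,X,0)|\longrightarrow\frac{1-\theta}{1-\theta-3|\bar B|\,\bar v(\theta,\xi;1)^2}\qquad(t_1\to T).$$
This limit is arbitrarily large if we take $\theta=\Theta$ near $\theta_*$, then $\iota'$ small, and then $\xi$ near $\xi_+(\Theta)$, so that $\bar v^2$ is near $\frac14$. A diagonal sequence proves (b). ∎

## 8. Proof of Theorem 2

**The data.** By Cauchy's estimate and the assumption on $\tilde u_0$,
$$h=(1+O(\delta_0))(1-e^{-y/\nu_0}),\qquad b_0(0)-b_0=\big(\tfrac16+O(\delta_0)\big)h.$$
For small $\delta_0$, (H) therefore holds, and so does (3.5), with $\sigma=4\nu_0$ and an absolute $N$. Since $h\le2$ everywhere and $h\ge\frac14$ on $[\frac12,1]$, (1.3) bounds $B$ below by an absolute positive constant. We enlarge $N$ so that $B\ge1/N$.

For $h=1-e^{-y/\nu_0}$, direct integration gives $1\le(1+\epsilon)G\le1+\nu_0l(\epsilon)$. The functional $T$ is decreasing in $h$ and homogeneous of degree $-1$. Hence $T=1+O(\delta_0)$.

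**A uniform neighbourhood of the axis.** For $\epsilon\le1$ we have $G\ge1/(N+1)$, so
$$\omega\le(N+1)(4\nu_0+N^2\epsilon),\qquad \epsilon\le(N+1)e^{-s}.$$
For small $\delta_0$ we can thus take $\epsilon_0$ to be an absolute constant. Then $C_*$, $\xi_*$ and $\mathcal E_*$ are absolute, and
$$\mathcal E(s)\le C(\delta_0+e^{-s/20}).$$
After decreasing $\delta_0$, we can take $s(t_2)$ to be absolute as well. Since $m(t_2)\le m(0)e^{s(t_2)}$, (7.3) shows that Theorem 1(a) holds with an absolute $X_0\in(0,1)$. This $X_0$ does not shrink when $\delta_0$ is decreased further.

**The rest of the channel.** Apply Lemma 6.1 in the original variables $(\theta,\xi)=(t,X)$, with $d\mu=dy$, $\alpha(y)=e^{-y/\nu_0}$ and
$$\xi=x-\alpha\theta\sin x,\qquad \bar v=-\alpha\sin x,\qquad \bar\rho=\frac1{1-\alpha\theta\cos x}.$$
Take $\xi_-=X_0(1+\theta)/4$ and $\xi_+=2\pi-\xi_-$.

For $0\le\alpha\theta\le1$, the map $x\mapsto\xi$ is a bijection of $(0,2\pi)$ with positive derivative. By compactness, the family is analytic near $\overline Q\times[0,1]$ for some absolute $\Theta\in(1,2)$. We have $\bar v\le0$ on the left side and $\bar v\ge0$ on the right side, so (6.2) holds. Finally, $\delta=O(\delta_0)$.

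For small $\delta_0$ we have $\delta\le\delta_*$ and $T<\Theta$, so the solution exists on $Q$ up to time $T$. This trapezoid, the region constructed in §7, and their $2\pi$-translates cover
$$([0,T]\times\mathbb R)\setminus(\{T\}\times2\pi\mathbb Z).$$
The pieces agree on overlaps by Lemma 2.1, and their union is good. Lemma 2.2 gives the periodic solution, and Theorem 1(a) gives (1.4). ∎
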